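\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\stm}[1]{\par\vspace{3mm}\noindent{\bf #1}\quad}
\newcommand{\pf}{\par\vspace{1mm}\noindent{\it Proof}\quad}
\newcommand{\eop}{\hfill$\Box$\par\vspace{2mm}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Nus}{\mathrm{Nu}}

\begin{document}

\noindent{\LARGE\bf The Malkus bound for two-dimensional\\[2mm] infinite Prandtl number convection,\\[2mm] up to any iterated logarithm}
\vspace{6mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}

We estimate the heat transport in two-dimensional Rayleigh--B\'enard convection at infinite Prandtl number between no-slip plates. For every $n$ we prove that $\Nus\leq C_n\Ra^{1/3}\log_n\Ra$, where $\log_n$ is the $n$-fold iterated logarithm. The bound holds for all time-dependent solutions, uniformly in the horizontal period. Hence any correction to the upper bound $\Ra^{1/3}$ predicted by Malkus grows more slowly than every iterated logarithm. The proof is a bootstrap over time scales, carried out in frames which follow the wall shear and its iterated Stokes drifts.

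\vspace{1mm}
\noindent{\footnotesize{\bf 2020 Mathematics Subject Classification}: 76R10, 35Q35, 76F35, 42B35}

\vspace{1mm}
\noindent{\footnotesize{\bf Keywords}: Rayleigh--B\'enard convection; Nusselt number; infinite Prandtl number; shear dispersion; Carleson measure.}

\section{Introduction}

At infinite Prandtl number, a two-dimensional fluid layer $(\mathbb R/\Gamma\mathbb Z)\times(0,1)$ heated from below is described by
\begin{equation}\label{RB}
\partial_tT+\mathbf u\cdot\nabla T=\Delta T,\qquad -\Delta\mathbf u+\nabla \pi=\Ra\,T\,e_z,\qquad \nabla\cdot\mathbf u=0,
\end{equation}
with the boundary conditions
\begin{equation}\label{BC}
T|_{z=0}=1,\qquad T|_{z=1}=0,\qquad \mathbf u|_{z=0}=\mathbf u|_{z=1}=0.
\end{equation}
The temperature $T$, the velocity $\mathbf u=(u,w)$ and the pressure $\pi$ are $\Gamma$-periodic in $x$, and $\Ra$ is the Rayleigh number. As usual we take $0\leq T\leq1$ initially. The solution is then smooth for $t>0$ and keeps these bounds. The heat transport is measured by the Nusselt number
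$$\Nus=\limsup_{t\to\infty}\frac1{t\,\Gamma}\int_0^t\int_0^\Gamma\int_0^1(wT-\partial_zT)\,dz\,dx\,dt'.$$

The model is used for very viscous fluids such as the Earth's mantle. The boundary layer theory of Malkus \cite{Ma54} predicts $\Nus\sim\Ra^{1/3}$, and it is a long-standing problem to prove the corresponding upper bound. The estimate $\Nus\lesssim\Ra^{1/2}$, valid at every Prandtl number, is due to \cite{Ho63} and \cite{DC96}. For \eqref{RB}, Constantin and Doering \cite{CD99} obtained $\Ra^{1/3}(\log\Ra)^{2/3}$, and Doering, Otto and Reznikoff \cite{DOR06} obtained $(\Ra\log\Ra)^{1/3}$. The best bound in the literature, in two as well as three dimensions, is
$$\Nus\lesssim\Ra^{1/3}(\log\log\Ra)^{1/3},$$
proved by Otto and Seis \cite{OS11}. Nobili and Otto \cite{NO17} showed that the background field method cannot give less than $\Ra^{1/3}$ times a positive power of $\log\Ra$. We refer to \cite{CNO16} for finite Prandtl numbers and to \cite{WD11} for stress-free plates. The survey \cite{No22} points out that the known no-slip bounds hardly distinguish two dimensions from three.

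In this paper we prove that for every $n\geq1$
\begin{equation}\label{main}
\Nus\leq C_n\,\Ra^{1/3}\log_n\Ra
\end{equation}
(Theorem 5.2). Here $\log_1r=\log(e+r)$, $\log_{n+1}=\log_1\circ\log_n$, and $C_n$ depends only on $n$. So in two dimensions the heat transport cannot exceed the Malkus law by any logarithmic or iterated logarithmic factor. We do not prove the bound with a constant in place of $\log_n\Ra$, and the argument does not cover three dimensions.

As in \cite{CD99} and \cite{OS11}, we start from the maximum principle and $L^\infty$-estimates for the Stokes system, and as in \cite{OS11} we evaluate the heat flux in the boundary layer. There $w\approx-\frac12z^2\partial_xs$, where $s$ is the wall shear. Each of about $\log\Ra$ dyadic horizontal scales contributes a bounded amount to $\partial_xs$, and the logarithms come from adding these contributions. The additional fact we use is that a scale which moves fluid vertically also shears all smaller scales. In a short time window, the temperature fluctuations at small scales are destroyed by shear dispersion, while the large scales have almost no net motion. Only logarithmically many scales lie in between (Lemma 3.3). The role of the wall shear in heat transfer goes back to Lighthill \cite{Li50}, and shear dispersion to Taylor \cite{Ta53}.

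This replaces the number of effective scales by a power of its logarithm. The main difficulty is to repeat the step on longer time windows. The improved bound holds only for time averages, and the instantaneous strain stays large. Fast oscillations of shear and strain produce a Stokes drift, which interacts with slower oscillations to produce a further drift, and so on. We follow these drifts by frames which are polynomial in $z$ (Definition 3.1). Their coefficients are iterated integrals, in the spirit of \cite{Yo36} and \cite{Ly98}, and each additional degree gives regularity on one more time scale (Lemma 3.5). The eddy flux of the smaller scales is controlled by the previous steps of the bootstrap (Proposition 4.1).

Section 2 fixes the notation and describes the velocity near the wall. The frames are studied in Section 3, and the temperature is estimated along them in Section 4. The bound \eqref{main} is derived in Section 5. The Stokes estimates are proved in the Appendix.

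\section{The basic set-up}

Fix $n\geq1$. The constants $C$, $c>0$ and those implied by $\lesssim$ and $O(\cdot)$ depend only on $n$ and may change from line to line.

Let $H=\Ra^{1/3}\geq3$. We multiply lengths by $H$ and times by $H^2$. Then \eqref{RB} holds with $\Ra=1$ in the layer $0<z<H$, and $\Nus=Hq$, where $q$ is the mean heat flux in the new variables. Let $L\geq H$ be a multiple of the new period, and let $\langle\cdot\rangle$ be the average over $x\in[0,L]$.

Choose $\chi_0\in C_c^\infty(\frac14,\frac34)$ with $\int\chi_0=1$. For a time interval $J$ of length one set
$$F=\int_J\int_0^1\chi_0\langle wT-\partial_zT\rangle\,dz\,dt,\qquad \mathcal E=\int_J\int_0^1\langle|\nabla T|^2\rangle\,dz\,dt.$$
We have
$$\partial_t\langle T\rangle+\partial_z\langle wT-\partial_zT\rangle=0,\qquad \frac12\frac d{dt}\int_0^H\langle T^2\rangle dz+\int_0^H\langle|\nabla T|^2\rangle dz=-\langle\partial_zT\rangle|_{z=0}.$$
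Since $T$ is bounded, the averages over $[0,t]$ of the flux at any height and of the total dissipation differ by $o(1)$ as $t\to\infty$. Hence $q\geq0$, and there is an interval $J\subset[1,\infty)$ with $F-\mathcal E/2\geq q/2-1$. We shift time so that $J=[0,1]$. Then
\begin{equation}\label{FE}
q\leq2F+2,\qquad\mathcal E\leq2F+2.
\end{equation}
From now on all times lie in $[0,1]$.

\stm{Lemma 2.1} There are $L$-periodic functions $s(x,t)$, $b(x,t)$ such that for $0\leq z\leq1$
\begin{equation}\label{exp}
u=zs+\tfrac12z^2b+O(1),\qquad w=-\tfrac12z^2\partial_xs+O(1),
\end{equation}
and
\begin{equation}\label{sb}
|s|\lesssim H,\qquad|\partial_xs|+|b|\lesssim\log H,\qquad|\partial_x^2s|+|\partial_xb|\lesssim1.
\end{equation}
Moreover, if $\lambda_B(t)$ is the mean of $\partial_xs$ over an interval $B$, then
\begin{equation}\label{Z1}
|\lambda_B-\lambda_{B'}|\lesssim1+\log(|B'|/|B|)\qquad\text{for }B\subset B'.
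\end{equation}

The proof is in the Appendix. By \eqref{Z1},
\begin{equation}\label{Z2}
|s(x,t)-s(x',t)-\lambda_B(t)(x-x')|\lesssim|B|\qquad\text{for }x,x'\in B.
\end{equation}

By dyadic intervals we mean the dyadic subintervals of $[0,L)$ and their translates by $L\mathbb Z$. The letters $Q,Q'$ always denote dyadic intervals of length at least one, and $\sum'$ is a sum over one period. Let $h_Q$ be $1$ on the left half of $Q$, $-1$ on the right half and $0$ elsewhere. Put $a_Q(t)=|Q|^{-1}\int h_Q\,\partial_xs\,dx$. Thus $|Q|a_Q$ is a second difference of $s$, and
\begin{equation}\label{haar}
|a_Q|\lesssim\min(1,H/|Q|),\qquad\partial_xs=\lambda_Q+\sum_{Q'\subset Q}a_{Q'}h_{Q'}+O(1)\quad\text{on }Q.
\end{equation}
Note that $\lambda_Q=0$ if $|Q|=L$.

We denote by $M$ the uncentered Hardy--Littlewood maximal operator in $x$. On periodic functions it is bounded in $L^2$ and of weak type $(1,1)$. We also need the Carleson embedding (cf. \cite[Chapter II]{St93}) and the John--Nirenberg inequality for martingales (cf. \cite{Ga73}).

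\stm{Lemma 2.2} (i) Let numbers $c_B\geq0$ be attached to a locally finite $L$-periodic family of intervals. Suppose that $\sum_{B\subset B_0}c_B\leq\Lambda|B_0|$ for every interval $B_0$. Then $\sum'c_B\inf_Bg\leq\Lambda\int_0^Lg\,dx$ for every periodic $g\geq0$.

(ii) Let $f_Q$ be periodic coefficients with $\sum_{Q\subset B}|Q|f_Q^2\lesssim|B|$ for every interval $B$. Then $\sup_{\ell}|\sum_{|Q|>\ell}f_Qh_Q|$ exceeds $m$ on a set of measure $\lesssim e^{-cm}L$ per period.

\vspace{3mm}
Finally we introduce the time scales. Set
$$m_0=\log H,\qquad\tau_k=2^{-\lceil(\log m_{k-1})^2\rceil},\qquad m_k=(\log\tau_k)^2,\qquad1\leq k\leq n.$$
Until the proof of Theorem 5.2 we assume that $H$ is large in terms of $n$. Then all $m_k$ are large, $\tau_1\leq\dots\leq\tau_n$ are small, and $m_n\lesssim(\log_{n+1}H)^4$. We shall use repeatedly that
\begin{equation}\label{sep}
m_{j-1}^C\,\tau_j^c\lesssim\tau_k^{c/2}\qquad\text{for }1\leq j\leq k.
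\end{equation}

A {\it $k$-window} is a dyadic subinterval of $[0,1]$ of length $\tau_k$. A {\it $k$-interval} is a union of consecutive $k$-windows, and a $0$-interval is any interval. By removing the largest $(k-1)$-interval and repeating this on what is left, we see that
\begin{equation}\label{dec}
\begin{array}{c}\text{an interval of length }\leq\tau_k\text{ splits into }O(1)\text{ pieces, each of which}\\ \text{is an }i\text{-interval of length }\leq\tau_{i+1}\text{ for some }0\leq i<k.\end{array}
\end{equation}
We write $\nu_k$ for the probability measure $\tau_k^{-1}dt\,dt'$ on the set of pairs $(t,t')$ lying in a common $k$-window.

\section{Moving frames}

\subsection{The effective strain}

Let $N=n+1$, and let $|P|$ be the Euclidean norm of the coefficients of a polynomial $P(z)=\sum_{l=0}^Np_lz^l$. Define a linear map by $\mathcal Nz^l=(1+\frac l2)z^{l+1}$ for $l<N$ and $\mathcal Nz^N=0$. Then
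\begin{equation}\label{N}
zP+\tfrac12z^2\partial_zP=\mathcal NP+(1+\tfrac N2)p_Nz^{N+1}.
\end{equation}
The left side is the rate of change of a graph $x=P(z)$ carried by the straining flow $(zx,-z^2/2)$. By \eqref{Z1} we can fix $C_0$ with $|\lambda_Q-\lambda_{\hat Q}|\,\|\mathcal N\|\leq C_0$ whenever $\hat Q$ is the parent of $Q$.

\stm{Definition 3.1} A {\it frame} for $Q$ on a time interval $K$ consists of a point $x_0\in Q$ and an absolutely continuous path $P(z,t)=\sum_{l=1}^Np_l(t)z^l$ such that
\begin{equation}\label{frame}
\partial_tP=zs(x_0,t)+\tfrac12z^2b(x_0,t)+\lambda_Q(t)\mathcal NP+r,
\end{equation}
where $\|P\|_{L^2(K)}\leq|Q|$ and $\|r\|_{L^2(K)}\leq C_0|Q|$.

\vspace{3mm}
A frame on $K$ is a frame on each subinterval of $K$. By the choice of $C_0$, a frame for $Q$ is also a frame for each ancestor of $Q$.

\stm{Definition 3.2} Let $I$ be a $k$-window. We call $Q$ {\it alive} on $I$ if it has a frame on $I$, and {\it dead} otherwise. We call $Q$ {\it frozen} on $I$ if it contains an alive $Q'$ with $|Q'|\leq\tau_k^2|Q|$. An interval which is alive but not frozen is {\it intermediate}. Set $\alpha^0_Q=a_Q$, and for $t\in I$
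$$\alpha_Q^k(t)=\begin{cases}\tau_k^{-1}\int_Ia_Q\,dt'&\text{if $Q$ is frozen on }I,\\ \alpha_Q^{k-1}(t)&\text{if $Q$ is intermediate on }I,\\0&\text{if $Q$ is dead on }I.\end{cases}$$

Frozen intervals are alive, and their ancestors are frozen. Two nested intermediate intervals have lengths within a factor $\tau_k^{-2}$ of each other. Hence each point lies in $O(\log(1/\tau_k))$ intermediate intervals.

If $Q$ is alive on $I$, it is alive on all smaller windows in $I$. By induction, $a_Q$, $\alpha_Q^{k-1}$ and $\alpha_Q^k$ then have the same integral over $I$. For a continuous function $y$ and $t,t'$ in a $j$-window, put
$$\delta_Q^jy=|y(t)|\ \text{ if $Q$ is dead},\qquad\delta_Q^jy=|y(t)-y(t')|\ \text{ if $Q$ is frozen},$$
and $\delta_Q^jy=0$ otherwise. Writing $a_Q=\alpha^i_Q+\sum_{j=1}^i(\alpha_Q^{j-1}-\alpha_Q^j)$, we obtain for every $i$-interval $K$
\begin{equation}\label{tel}
\Big|\int_Ka_Qy\,dt\Big|\leq\int_K|\alpha_Q^iy|\,dt+\sum_{j=1}^i\int_{K\times K}|\alpha_Q^{j-1}(t)|\,\delta_Q^jy\,d\nu_j.
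\end{equation}
We shall sum such terms over $Q$ by H\"older's inequality in the form
\begin{equation}\label{hol}
\sum|Q||\alpha_Q|\delta_Q\leq\Big(\sum|Q|\delta_Q^2\Big)^{3/7}\Big(\sum|Q||\alpha_Q|^{7/4}\delta_Q^{1/4}\Big)^{4/7}.
\end{equation}

\stm{Lemma 3.3} (i) For $0\leq k\leq n$, every $t$ and every interval $B$,
\begin{equation}\label{car}
\sum_{Q\subset B}|Q||\alpha_Q^k(t)|^{7/4}\lesssim m_k|B|.
\end{equation}

(ii) For $1\leq k\leq n$ there is a periodic set $Y_k$, of measure $\lesssim\tau_kL$ per period, with the following property. If $Q\not\subset Y_k$ is alive on a $k$-window $I$, then $|\int_I\lambda_Q\,dt|\lesssim m_k\tau_k$.

\pf For $k=0$, (i) follows from \eqref{haar}. Let $k\geq1$, $\tau=\tau_k$, and fix a $k$-window $I$. Let $f(x)$ be the time primitive of $\tau^{-1}s(x,\cdot)$ with mean zero on $I$, regarded as an element of $L^2(I,dt/\tau)$. By \eqref{Z2}, on each interval $B$ the function $f$ is affine up to an error of norm $O(|B|)$.

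The coefficient of $z$ in \eqref{frame} gives $\dot p_1=s(x_0,\cdot)+r_1$. Hence an alive $Q'$ contains a point $x_0$ with $\|f(x_0)\|\lesssim\tau^{-3/2}|Q'|$. Consequently each frozen $Q$ contains a point where $\|f\|\lesssim|Q|$.

For frozen $Q$, let $d_Q|Q|$ be the largest length of a dyadic subinterval which is not frozen. Here intervals of length less than one count as not frozen. Let $A$ be the primitive of $a_Q$ with mean zero on $I$. We claim that
\begin{equation}\label{dQ}
\int_IA^2dt\lesssim\tau^3d_Q^2.
\end{equation}
This is clear if $d_Q>1/8$. Otherwise $Q$ consists of at least four frozen intervals of length $\ell=2d_Q|Q|$. The union of three consecutive ones contains two points at distance at least $\ell$ where $\|f\|\lesssim\ell$. Since $f$ is affine there up to $O(\ell)$, we get $\|f\|\lesssim\ell$ on this union, and so on all of $Q$. As $|Q|A/\tau$ is a second difference of $f$, \eqref{dQ} follows.

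Since $|A'|\lesssim1$, \eqref{dQ} implies $\sup|A|\lesssim\tau d_Q^{2/3}$, and therefore $|\alpha_Q^k|\lesssim d_Q^{2/3}$. The maximal non-frozen dyadic intervals $S$ are disjoint, so
\begin{equation}\label{fro}
\sum_{Q\subset B\text{ frozen}}|Q||\alpha_Q^k|^{7/4}\lesssim\sum_{S\subset B}\ \sum_{Q\supset S}|Q|\Big(\frac{|S|}{|Q|}\Big)^{7/6}\lesssim|B|.
\end{equation}
The intermediate intervals add $O(|B|\log(1/\tau))$. This proves (i).

If $Q$ is alive and $x\in Q$, then $\lambda_Q=\sum_{Q'\supsetneq Q}a_{Q'}h_{Q'}(x)$, and all these $Q'$ are alive. Average over $I$. The intermediate $Q'$ contribute $O(\log(1/\tau))$. By \eqref{fro} and Lemma 2.2(ii), the frozen ones contribute at most $m_k$, unless $x$ lies in a set of measure $\lesssim e^{-cm_k}L$ per period which is independent of $Q$. We take for $Y_k$ the union of these sets over the $\tau^{-1}$ windows.\eop

\subsection{Estimates for the frames}

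We call $Q$ {\it $k$-regular} if $Q\not\subset\bigcup_{1\leq j<k}Y_j$. This property passes to ancestors. For a function $f$ of time, let $f_j$ be the function equal on each $j$-window to the mean of $f$ there, and let $f_0=f$.

\stm{Lemma 3.4} Let $Q$ be $k$-regular and have a frame on an $i$-interval $K$, where $i<k$. Then
$$\Big|\int_Kf\lambda_Q\,dt\Big|\lesssim m_i\int_K|f|\,dt+\sum_{j=1}^im_{j-1}\int_K|f-f_j|\,dt.$$

\pf By Lemma 3.3(ii), $|\int_Kg\lambda_Q|\lesssim m_j\int_K|g|$ if $g$ is constant on $j$-windows and $1\leq j\leq i$. For $j=0$ this holds for all $g$ by \eqref{sb}. Apply it to the terms of $f=f_i+\sum_{j=1}^i(f_{j-1}-f_j)$, and use $\int_K|f_{j-1}-f_j|\leq\int_K|f-f_j|$.\eop

\stm{Lemma 3.5} Let $Q$ be $k$-regular, let $(x_0,P)$ be a frame for $Q$ on $K$ with $|K|\leq\tau_k$, and let $t,t'\in K$.

(i) For $k<l\leq N$ we have $|p_l(t)-p_l(t')|\lesssim\tau_k^c|Q|$.

(ii) Let $(x_0',P')$ be a frame on $K$ for some $Q'$. Let $B$ be the smallest interval containing $Q\cup Q'$, and $D=x_0+P-x_0'-P'$. Then
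$$|D(t')-D(t)|\lesssim\tau_k^c\,(|D(t)|+|B|).$$

\pf (i) We use induction on $k$. By \eqref{frame}, $\dot p_l=\frac{l+1}2\lambda_Qp_{l-1}+r_l$, with the extra term $b/2$ if $l=2$. The integral of $r_l$ is $O(\tau_k^{1/2}|Q|)$. The case $l=2$ occurs only for $k=1$, and then the integral of $b$ is $O(m_0\tau_1)$.

Split the interval between $t$ and $t'$ as in \eqref{dec}, and apply Lemma 3.4 to $f=p_{l-1}$ on each piece. For $1\leq j<k$ we have $l-1>j$, so $|f-f_j|\lesssim\tau_j^c|Q|$ by the induction hypothesis. A piece which is an $i$-interval therefore contributes $\lesssim(m_i\tau_{i+1}^{1/2}+\sum_{j=1}^im_{j-1}\tau_j^c)|Q|$. We conclude by \eqref{sep}.

(ii) If $|B|\geq L$, then $\lambda_B=O(1)$. Otherwise $\lambda_B=\lambda_{\hat Q}+O(1)$, where $\hat Q\supset Q$ is dyadic with length comparable to $|B|$. By \eqref{dec} and Lemma 3.4 for $\hat Q$ with $f=1$, the integral of $\lambda_B$ over any subinterval of $K$ is $O(\tau_k^c)$. Since $\mathcal N1=z$, \eqref{sb}--\eqref{Z2} give $\partial_tD=\lambda_B\mathcal ND+E$, where
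$$|E|\lesssim|B|+\Big(1+\log\frac{|B|}{|Q|}\Big)|P|+\Big(1+\log\frac{|B|}{|Q'|}\Big)|P'|+|r|+|r'|.$$
Thus $\int_K|E|\,dt\lesssim\tau_k^{1/2}|B|$. The propagator of the linear equation is $\exp(\mathcal N\int\lambda_B\,dt)=\mathrm{Id}+O(\tau_k^c)$, and Duhamel's formula gives the claim.\eop

\section{The temperature in the boundary layer}

Define the Haar coefficients of the temperature by
$$\theta_Q(t)[\chi]=\frac1{|Q|}\iint T(x,z,t)h_Q(x)\chi(z)\,dx\,dz.$$
Let $\|\cdot\|_k$ be the norm dual to the $C^{k+1}$ functions $\chi$ supported in $[\frac14,\frac34]$. For $t,t'$ in a $k$-window $I$ and $Q$ frozen on $I$, put
$$e_Q(t,t')=\min\Big(1,\ \inf\frac{|P(t)|+|P(t')|+\|P\|_{L^2(I)}}{|Q|}\Big),$$
where the infimum is over the frames for $Q$ on $I$. Set
$$\beta_Q^k(t,t')=\begin{cases}\|\theta_Q(t)\|_k&\text{if $Q$ is dead on }I,\\ \|\theta_Q(t)-\theta_Q(t')\|_k+e_Q(t,t')&\text{if $Q$ is frozen on }I,\\0&\text{otherwise.}\end{cases}$$
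Then $\beta^k_Q\lesssim1$. With $\sigma=1/(4n+4)$ let
$$g_k(x,t,t')=\sum_{Q\ni x}|\alpha_Q^{k-1}(t)|^{7/4}\,\beta_Q^k(t,t')^\sigma.$$
The bootstrap concerns the following statement.

\vspace{2mm}
\noindent{\bf Property (H$_k$)}\quad There is $c_k>0$, depending only on $n$, with $\int\langle g_k\rangle\,d\nu_k\lesssim\tau_k^{2c_k}$.

\vspace{2mm}
If (H$_j$) holds, we set
$$Z_j=\big\{x:\ \nu_j\{(t,t'):Mg_j(x,t,t')>1\}>\tau_j^{c_j}\big\}.$$
By the weak type inequality and Chebyshev's inequality, $Z_j$ has measure $\lesssim\tau_j^{c_j}L$ per period. We call $Q$ {\it $k$-good} if it contains a point $x_*\notin\bigcup_{1\leq j<k}(Y_j\cup Z_j)$. In particular every $Q$ is $1$-good.

\subsection{Transport along a frame}

Let $(x_0,P)$ be a frame for $Q$ on $K$, and write $\ell=|Q|$ and $R(t)=1+|P(t)|/\ell$. Then $\int_KR^2dt\lesssim1$. For $\Phi$ supported in $[-1,1]\times[\frac14,\frac34]$ put
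$$\xi=\frac{x-x_0-P(z,t)}\ell,\qquad\varphi(x,z,t)=\Phi(\xi,z),\qquad\mu_t[\Phi]=\frac1\ell\iint T\varphi\,dx\,dz.$$
Also let $d(t)=\ell^{-1}\int_0^1\int_{|\xi|\leq1}|\nabla T|\,dx\,dz$.

\stm{Proposition 4.1} Let $1\leq k\leq n$, and suppose that (H$_j$) holds for $1\leq j<k$. If $Q$ is $k$-good and $|K|\leq\tau_k$, then for $t_1,t_2\in K$
\begin{equation}\label{mu}
|\mu_{t_2}[\Phi]-\mu_{t_1}[\Phi]|\lesssim\Big(\tau_k^c+\min\Big\{\int_KR^2dt,\ \|d\|_{L^2(K)}\Big\}\Big)\|\Phi\|_{C^{k+1}}.
\end{equation}

\pf We use induction on $k$, and normalize $\|\Phi\|_{C^{k+1}}=1$.

[Step 1] We compute the time derivative. The temperature equation gives
$$\frac d{dt}\mu_t[\Phi]=\frac1\ell\iint T\,(\partial_t+\mathbf u\cdot\nabla+\Delta)\varphi\,dx\,dz.$$
The term with $\Delta\varphi$ is $O(R^2)$. After an integration by parts it is also $O(Rd)$. This accounts for the minimum in \eqref{mu}.

Let $a^<=\sum_{|Q'|\leq\ell}a_{Q'}h_{Q'}$. On the support of $\varphi$ we have $|x-x_0|\lesssim\ell R$. So Lemma 2.1 and \eqref{haar} give
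\begin{align*}
u&=zs(x_0,t)+\tfrac12z^2b(x_0,t)+z\lambda_Q(\ell\xi+P)+O(\ell R\log2R),\\
w&=-\tfrac12z^2(\lambda_Q+a^<)+O(\log2R).
\end{align*}
We insert these in $\ell(\partial_t+\mathbf u\cdot\nabla)\xi=u-\partial_tP-w\partial_zP$ and use \eqref{N} and \eqref{frame}. The result is
\begin{equation}\label{id}
(\partial_t+\mathbf u\cdot\nabla)\varphi=\lambda_Q\Big(\Phi_1+\frac{p_N}\ell\Phi_2\Big)(\xi,z)-a^<\Psi_t+O\Big(R\log2R+\frac{|r|}\ell\Big),
\end{equation}
where
$$\Phi_1=z\xi\partial_\xi\Phi-\tfrac12z^2\partial_z\Phi,\qquad\Phi_2=(1+\tfrac N2)z^{N+1}\partial_\xi\Phi,\qquad\Psi_t=\tfrac12z^2\partial_z\varphi(\cdot,\cdot,t).$$
The last term in \eqref{id} contributes $O(\tau_k^c)$ by H\"older's inequality. For the other two terms we may assume, by \eqref{dec}, that we integrate over an $i$-interval $K$ with $|K|\leq\tau_{i+1}$ and $i<k$.

[Step 2] We estimate the strain of the larger scales. It contributes $\int_Kf\lambda_Q\,dt$, where $f=\mu_t[\Phi_1]+\ell^{-1}p_N\mu_t[\Phi_2]$. Clearly $|f|\lesssim R$. Let $I\subset K$ be a $j$-window with $1\leq j\leq i$. By Lemma 3.5(i), the oscillation of $p_N/\ell$ on $I$ is $O(\tau_j^c)$. In particular $|p_N|/\ell\lesssim R_j\lesssim\tau_j^{-1/2}$ on $I$, where $R_j$ is the mean of $R$. Together with \eqref{mu} at level $j$, this gives
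$$|f-f_j|\lesssim\tau_j^cR_j+\tau_j^{-1/2}\int_IR^2dt\qquad\text{on }I.$$
Summing over $I$ we find $\int_K|f-f_j|\,dt\lesssim\tau_j^c$. By Lemma 3.4 and \eqref{sep},
$$\Big|\int_Kf\lambda_Q\,dt\Big|\lesssim m_i\tau_{i+1}^{1/2}+\sum_{j=1}^im_{j-1}\tau_j^c\lesssim\tau_k^c.$$

[Step 3] We estimate the eddy flux of the smaller scales. Up to sign it equals
$$\frac1\ell\sum_{|Q'|\leq\ell}|Q'|\int_Ka_{Q'}y_{Q'}\,dt,\qquad y_{Q'}(t)=\frac1{|Q'|}\iint Th_{Q'}\Psi_t\,dx\,dz,$$
and we apply \eqref{tel} to each $Q'$. We have $|y_{Q'}|\lesssim R$, and Bessel's inequality gives $\sum|Q'|y_{Q'}^2\lesssim\ell R^2$. Only those $Q'$ within distance $C\ell R$ of $x_0$ have $y_{Q'}\neq0$. By \eqref{hol} and \eqref{car}, the first terms in \eqref{tel} contribute at most
$$Cm_i\int_KR^{11/7}dt\lesssim m_i\tau_{i+1}^{1/7}\lesssim\tau_k^c.$$

Now let $t,t'$ lie in a $j$-window $I\subset K$, $1\leq j\leq i$, and put $\rho=R(t)+R(t')$. The relevant $Q'$ lie in an interval $B\supset Q$ of length $C\rho\ell$. We claim that
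\begin{equation}\label{del}
\delta^j_{Q'}y_{Q'}\lesssim\rho\min\Big\{1,\ \rho^{n+1}\Big(\beta^j_{Q'}+\frac{|Q'|}\ell+\tau_j^c\Big)\Big\}.
\end{equation}
Indeed, for a fixed $x'\in Q'$,
$$y_{Q'}(t)=\theta_{Q'}(t)[\Psi_t(x',\cdot)]+O(R|Q'|/\ell),\qquad\|\Psi_t(x',\cdot)\|_{C^{j+1}}\lesssim R^{j+2}.$$
This proves \eqref{del} for dead $Q'$. For frozen $Q'$ there is the further term
$$\|\Psi_t-\Psi_{t'}\|_{L^\infty}\lesssim\rho\,|P(t)-P(t')|/\ell.$$
If $e_{Q'}(t,t')=1$, then $\beta^j_{Q'}\geq1$ and \eqref{del} is trivial. Otherwise $Q'$ has a frame on $I$ with $|P'(t)|+|P'(t')|\leq|Q'|$. Lemma 3.5(ii) then gives $|P(t)-P(t')|\lesssim|Q'|+\tau_j^c\rho\ell$, and \eqref{del} follows.

By \eqref{del} and the choice of $\sigma$,
$$(\delta^j_{Q'}y_{Q'})^{1/4}\lesssim\rho^{1/2}\big((\beta^j_{Q'})^\sigma+(|Q'|/\ell)^\sigma+\tau_j^{c}\big).$$
We sum the three terms in brackets over $Q'\subset B$ with $|Q'|\leq\ell$, against the weights $|Q'||\alpha^{j-1}_{Q'}(t)|^{7/4}$. The first sum is $\lesssim|B|\min\{m_{j-1},Mg_j(x_*,t,t')\}$. The second is a geometric series bounded by $C|B|$. The third is $\lesssim|B|m_{j-1}\tau_j^c\lesssim|B|$. So \eqref{hol} yields
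$$\frac1\ell\sum_{|Q'|\leq\ell}|Q'||\alpha_{Q'}^{j-1}(t)|\,\delta^j_{Q'}y_{Q'}\lesssim\rho^{12/7}\big(1+m_{j-1}\mathbf 1_{\{Mg_j(x_*,t,t')>1\}}\big).$$
We have $\int_{K\times K}\rho^2d\nu_j\lesssim1$ and $x_*\notin Z_j$. By H\"older's inequality, the integral of the right side over $K\times K$ is $\lesssim|K|^{1/7}+m_{j-1}\tau_j^{c_j/7}\lesssim\tau_k^c$.\eop

\subsection{Dead and frozen scales}

\stm{Proposition 4.2} Let $1\leq k\leq n$. Suppose that (H$_j$) holds for $1\leq j<k$ and that $\mathcal E\lesssim m_{k-1}$. Then (H$_k$) holds.

\pf Write $\tau=\tau_k$, $m=m_{k-1}$ and $\omega_Q(t)=|Q||\alpha_Q^{k-1}(t)|^{7/4}$. By \eqref{car}, $\sum'\omega_Q\lesssim mL$. In view of H\"older's inequality and \eqref{sep}, it suffices to show that
\begin{equation}\label{goal}
\int{\sum}'\omega_Q(t)\,\beta_Q^k(t,t')\,d\nu_k\lesssim m^C\tau^cL.
\end{equation}
The intervals which are not $k$-good lie in a set of measure $\lesssim\tau^cL$ per period. Applying \eqref{car} to the maximal ones, we see that they satisfy \eqref{goal}. From now on $Q$ is $k$-good, $\ell=|Q|$, and $t,t'$ lie in a $k$-window $I$.

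Let $\chi$ be supported in $[\frac14,\frac34]$ with $\|\chi\|_{C^{k+1}}\leq1$. Given $x_0\in Q$ and $0<\eta<1$, choose a smooth $h(\xi)$ which is supported in $[-1,1]$, has integral zero, is within $\eta$ of $h_Q(x_0+\ell\xi)$ in $L^1$, and satisfies $\|h\|_{C^{k+1}}\lesssim\eta^{-C}$. For any frame based at $x_0$,
\begin{equation}\label{app}
\mu_t[h\chi]=\theta_Q(t)[\chi]+O(\eta+|P(t)|/\ell).
\end{equation}

[Step 1] Let $Q$ be frozen. We use \eqref{app} and \eqref{mu}, with the first term in the minimum, for frames approaching the infimum in $e_Q$. This gives $\beta_Q^k\lesssim\eta+\eta^{-C}(\tau^c+e_Q)$. Taking for $\eta$ a small power of $\tau$, we get
$$\beta_Q^k\lesssim\tau^c+\tau^{-1/4}e_Q.$$
Let $e(x,t,t')$ be the value of $e_Q$ for the smallest frozen $Q$ containing $x$, and let $e=0$ if there is none. Frames pass to ancestors, so $e_Q\leq\inf_Qe$ for every frozen $Q$. By Lemma 2.2(i), $\sum'\omega_Qe_Q\lesssim m\int_0^Le\,dx$, the sum being over frozen $Q$. A frozen $Q$ has a frame with $\|P\|_{L^2(I)}\leq\tau^2|Q|$, so the mean of $e(x,\cdot,\cdot)$ over $I\times I$ is $O(\tau^{3/2})$. Thus the frozen intervals satisfy \eqref{goal}.

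[Step 2] Let $Q$ be dead, and fix $t\in I$. Let $x_0=x_Q$ be the center of $Q$, and let $P=P_Q$ solve \eqref{frame} with $r=0$ and $P(t)=0$. Since $Q$ is dead, $\|P\|_{L^2(I)}>\ell$. Choose an interval $K=K_Q$ with $t\in K\subset I$ and $\|P\|_{L^2(K)}=\ell$. Then $(x_0,P)$ is a frame on $K$. Put
$$\gamma_Q=\|d\|_{L^2(K)},\qquad v(z,t')=\partial_zP(z,t')/\ell,\qquad V(z)=\int_Kv(z,t')^2dt'.$$
The polynomial $V$ is nonnegative and has degree less than $2N$. Its norm is comparable to one, because $P$ has no constant term. Hence $\{V<\eta^{1/2}\}\cap[0,1]$ has measure $O(\eta^c)$. The function $\chi_1=\chi/(V+\eta)$ therefore satisfies
\begin{equation}\label{chi}
\|\chi_1\|_{C^{k+1}}\lesssim\eta^{-C},\qquad\|\chi-\chi_1V\|_{L^1}\lesssim\eta^c.
\end{equation}

Let $G$ be the compactly supported primitive of $h$. At fixed $x$ we have
$$\partial_z\big(G(\xi)\chi_1v\big)=G(\xi)\,\partial_z(\chi_1v)-h(\xi)\chi_1v^2.$$
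We multiply by $T$ and integrate by parts. For $t'\in K$ this gives
$$|\mu_{t'}[h\chi_1v(\cdot,t')^2]|\lesssim\eta^{-C}\,\frac{|P(t')|}\ell\,(1+d(t')).$$
By \eqref{mu}, replacing $\mu_{t'}$ by $\mu_t$ on the left costs $\lesssim\eta^{-C}(\tau^c+\gamma_Q)|P(t')|^2/\ell^2$. Integration over $t'\in K$ gives $|\mu_t[h\chi_1V]|\lesssim\eta^{-C}(\tau^c+\gamma_Q)$. We now apply \eqref{app} with $\chi_1V$ in place of $\chi$, and then \eqref{chi}. Since $P(t)=0$, we obtain $\beta_Q^k\lesssim\eta^c+\eta^{-C}(\tau^c+\gamma_Q)$. Taking again for $\eta$ a small power of $\tau$,
\begin{equation}\label{dead}
\beta_Q^k\lesssim\tau^c+\tau^{-1/4}\gamma_Q.
\end{equation}

[Step 3] It remains to sum the $\gamma_Q$. Keep $t$ fixed, and fix also $t'\in I$ and $z\in[0,1]$. For each $k$-good dead $Q$ with $t'\in K_Q$, let $B_Q$ be the interval with center $x_Q+P_Q(z,t')$ and length $2|Q|$. Suppose that $B_Q$ and $B_{Q'}$ lie in an interval $B_0$. Both frames vanish at time $t$, so Lemma 3.5(ii) on $K_Q\cap K_{Q'}$ gives
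$$|x_Q-x_{Q'}|\leq|B_0|+C\tau^c(|x_Q-x_{Q'}|+|B_0|).$$
Since $\tau$ is small, $|x_Q-x_{Q'}|\leq3|B_0|$. By \eqref{car} it follows that $\sum_{B_Q\subset B_0}\omega_Q(t)\lesssim m|B_0|$. We apply Lemma 2.2(i) to $(M|\nabla T|)^2$ and obtain
$${\sum}'\omega_Q(t)\Big(\frac1{|B_Q|}\int_{B_Q}|\nabla T(x,z,t')|\,dx\Big)^2\lesssim m\int_0^L|\nabla T(x,z,t')|^2dx.$$
Now integrate over $z\in[0,1]$ and $t'\in I$, and finally over $t\in[0,1]$. This yields
$$\int_0^1{\sum}'\omega_Q\gamma_Q^2\,dt\lesssim m\tau\mathcal EL\lesssim m^2\tau L.$$
By \eqref{dead} and the Cauchy--Schwarz inequality, the dead intervals satisfy \eqref{goal}.\eop

\section{The bound on the Nusselt number}

\stm{Lemma 5.1} Let $0\leq k\leq n$. If (H$_j$) holds for $1\leq j\leq k$, then $|F|\lesssim m_k$.

\pf Let $y_Q(t)=\theta_Q(t)[\frac12z^2\chi_0]$. The term with $\partial_zT$ in $F$ is $O(1)$ after an integration by parts. So \eqref{exp} and \eqref{haar} give
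$$F=-\frac1L{\sum}'|Q|\int_0^1a_Qy_Q\,dt+O(1).$$
We have $|y_Q|\lesssim1$ and $\sum'|Q|y_Q^2\lesssim L$. Also $\delta^j_Qy_Q\lesssim\beta_Q^j\lesssim1$, so that $(\delta^j_Qy_Q)^{1/4}\lesssim(\beta_Q^j)^\sigma$. We apply \eqref{tel} with $K=[0,1]$ and $i=k$, and then \eqref{hol} and \eqref{car}:
$$|F|\lesssim1+m_k^{4/7}+\sum_{j=1}^k\Big(\int\langle g_j\rangle\,d\nu_j\Big)^{4/7}\lesssim m_k.$$
\eop

\stm{Theorem 5.2} For every $n\geq1$ there is a constant $C_n$ with the following property. For all $\Ra\geq27$ and $\Gamma>0$, every solution of \eqref{RB}--\eqref{BC} with initial temperature between $0$ and $1$ satisfies
$$\Nus\leq C_n\,\Ra^{1/3}\log_n\Ra.$$

\pf By \eqref{exp} and \eqref{sb}, $|F|\lesssim m_0=\log H$ for all $H\geq3$. In view of \eqref{FE}, this proves the theorem when $H$ is bounded in terms of $n$.

Let $H$ be large and $1\leq k\leq n$. Suppose that (H$_j$) holds for $1\leq j<k$, which is no assumption when $k=1$. Lemma 5.1 gives $|F|\lesssim m_{k-1}$, and so $\mathcal E\lesssim m_{k-1}$ by \eqref{FE}. Proposition 4.2 then gives (H$_k$). By induction (H$_1$), \dots, (H$_n$) all hold. Using Lemma 5.1 and \eqref{FE} once more, we find
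$$q\lesssim m_n\lesssim(\log_{n+1}H)^4\lesssim\log_nH.$$
Since $\Nus=Hq$ and $H=\Ra^{1/3}$, the theorem follows.\eop

\section*{Appendix}

We prove Lemma 2.1. Frequency-localized $L^\infty$-estimates of the following kind were used in \cite{OS11}; we include a proof to keep the paper self-contained.

The horizontal mean of $u$ satisfies $\partial_z^2\langle u\rangle=0$ and vanishes on the plates, so it is zero. Hence $\mathbf u=(\partial_z\psi,-\partial_x\psi)$, where $\langle\psi\rangle=0$ and
$$\Delta^2\psi=\partial_xT,\qquad\psi=\partial_z\psi=0\quad\text{at }z=0,H.$$
Choose an even smooth $\phi$, supported in $\{\frac12\leq|\kappa|\leq2\}$, with $\sum_{j\in\mathbb Z}\phi(2^j\kappa)=1$ for $\kappa\neq0$. Let $\psi_j$ be obtained from $\psi$ by the horizontal Fourier multiplier $\phi(2^j\kappa)$.

\stm{Lemma A.1} For $j\in\mathbb Z$, $0\leq l\leq2$ and $0\leq i\leq4$,
$$|\partial_x^l\partial_z^i\psi_j|\lesssim2^{j(3-l-i)}\min(1,2^{-j}H)^{4-i}.$$

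\pf For $h>0$ and $\frac12\leq|\kappa|\leq2$, let $f=\mathcal G_\kappa g$ solve $(\partial_z^2-\kappa^2)^2f=g$ on $(0,h)$, with $f=f'=0$ at both ends. We first show that
$$\|f^{(i)}\|_{L^\infty}\lesssim\min(1,h)^{4-i}\|g\|_{L^\infty}.\eqno(\mathrm A.1)$$
We may take $g$ real with $|g|\leq1$. The quadratic form $\int(f''^2+2\kappa^2f'^2+\kappa^4f^2)$ controls the $H^2$-norm.

Let $h\geq1$. Test the equation with $f\exp(-\epsilon(1+(z-z_0)^2)^{1/2})$, where $\epsilon$ is a small absolute constant. The terms with derivatives of the weight are absorbed. Thus $f$ is bounded in $H^2$ on every unit subinterval. The equation then bounds $f$ there in $H^4$, hence in $C^3$, and finally it bounds $f^{(4)}$.

Let $h<1$. Testing with $f$ and using Poincar\'e's inequality gives $\|f''\|_{L^2}\lesssim h^{5/2}$. The equation gives $\|f^{(4)}\|_{L^1}\lesssim h$. By Rolle's theorem each of $f,f',f'',f'''$ has a zero. Integrating, we obtain (A.1) for $i\leq3$, and the case $i=4$ follows from the equation.

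Since $\partial_\kappa\mathcal G_\kappa=4\kappa\,\mathcal G_\kappa(\partial_z^2-\kappa^2)\mathcal G_\kappa$, the first two $\kappa$-derivatives of $\mathcal G_\kappa$ also satisfy (A.1). Now divide lengths by $2^j$, so that $h=2^{-j}H$. In these variables $2^{-3j}\psi_j$ is the horizontal convolution of $T$ with the operator-valued kernel
$$\frac1{2\pi}\int e^{\mathrm i\kappa x}\,\mathrm i\kappa\,\phi(\kappa)\,\mathcal G_\kappa\,d\kappa.$$
Two integrations by parts show that $\partial_x^l\partial_z^i$ of this kernel has norm $\lesssim(1+x^2)^{-1}\min(1,h)^{4-i}$ on $L^\infty(0,h)$. Since $|T|\leq1$, the lemma follows.\eop

\noindent{\it Proof of Lemma 2.1}\quad Put $s_j=\partial_z^2\psi_j|_{z=0}$, $b_j=\partial_z^3\psi_j|_{z=0}$, $s=\sum_{j\geq0}s_j$ and $b=\sum_{j\geq0}b_j$. Summing the bounds of Lemma A.1 gives \eqref{sb}. For $j<0$ we have $|\nabla\psi_j|\lesssim4^j$. For $j\geq0$ and $0\leq z\leq1$, Taylor's formula gives
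$$\partial_z\psi_j=zs_j+\tfrac12z^2b_j+O(2^{-j}),\qquad\partial_x\psi_j=\tfrac12z^2\partial_xs_j+O(2^{-j}).$$
This proves \eqref{exp}. Finally, $|s_j|\lesssim2^j$ and $|\partial_x^2s_j|\lesssim2^{-j}$ imply that
$$\lambda_B=\sum_{j\geq0,\ 2^j\geq|B|}\partial_xs_j(x)+O(1)\qquad\text{for }x\in B.$$
Since $|\partial_xs_j|\lesssim1$, \eqref{Z1} follows.\eop

\end{document}
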